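\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\fv}{\mathfrak v}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Rayleigh damping of long waves among random conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

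\begin{document}
\maketitle

\begin{abstract}
We determine how long a wave of small wave number $\omega$ travels through a medium of independent random conductances on $\Z^d$, $d\ge2$, before it is scattered. The contrast of the medium is arbitrary. We prove that the averaged wave decays exponentially at an explicit rate of order $\omega^{d+1}$, which is Rayleigh's law. It follows that the wave equation homogenizes for times $t\ll\omega^{-d-1}$ and ceases to do so at $t\asymp\omega^{-d-1}$. Corrector methods reach $t\ll\omega^{-d/2-1}$. We also show that an eigenfunction of energy of order $\omega^2$ cannot concentrate on a length polynomially smaller than $\omega^{-d-1}$. The proof uses a stopping rule like that of He and Knowles for Wigner matrices. After the scales below the wavelength have been removed, we expand the Green function recursively around its mean, end the recursion by a stopping rule, and derive a Schwinger-Dyson equation whose self-energy is almost constant across the spectral line.
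\end{abstract}

\section{Introduction}

\subsection{Long waves in a random medium}
We label the edges of $\Z^d$ by pairs $e=(x,i)$, where $e$ joins $x$ to $x+\mathrm e_i$, and set $\nabla u(e)=u(x+\mathrm e_i)-u(x)$. Given random conductances $a=(a_e)$, we consider the wave equation
\[
\partial_t^2u+Hu=0,\qquad H:=\nabla^*a\nabla .
\]

\begin{definition}\label{def:medium}
Throughout, $d\ge2$ and $0<\lambda<1$. The conductances $a_e$ are independent and identically distributed, take values in $[\lambda,1]$, and have positive variance.
\end{definition}

For a polynomial $F$, the operator $\E F(H)$ is a Fourier multiplier with a continuous symbol, and this symbol is nonnegative if $F\ge0$ on $[0,4d]$. Hence for every wave vector $\xi$ there is a probability measure $\mu_\xi$ on $[0,4d]$ such that
\[
(\E F(H))(\xi)=\int F\,\dd\mu_\xi
\]
for all continuous $F$. In physics $\mu_\xi$ is known as the dynamical structure factor. Its position gives the frequency of sound at wave vector $\xi$, and its width gives the attenuation.

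Homogenization theory describes the position. Identify $p\in\R^d$ with the constant field $p(x,i)=p_i$. There is a unique stationary square integrable field $\psi_p$ such that $\psi_p-p$ is an $L^2$-limit of gradients of stationary functions and $\nabla^*a\psi_p=0$ \cite{Kun}. By the symmetries of the lattice, $\E[a\psi_p]=\bar a\,p$ for a number $\bar a\in[\lambda,1]$. For small $\xi$ the measure $\mu_\xi$ concentrates near $\bar a|\xi|^2$.

The width is the subject of a prediction that goes back to Rayleigh \cite{Ray}; see \cite{JSS} for elastic media. A long wave should be scattered at a rate proportional to $|\xi|^{d+1}$, however strong the disorder is. Simulations of glasses relate the prefactor to the fluctuations of the effective moduli \cite{KRBL}. The corresponding mathematical problem is to find the time at which homogenization of the wave equation breaks down, and to describe the averaged wave at that time. We solve it for the media of Definition \ref{def:medium}.

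\subsection{Results}
Order the edges lexicographically, and let $\cF_e$ be generated by the $a_{e'}$ with $e'\le e$. Let a prime indicate that $a_e$ has been replaced by an independent copy. For $p,q\in\R^d$ define
\begin{equation}\label{def:v}
\fv(p,q):=\sum_{e=(0,1),\dots,(0,d)}\E\Big[\E\big[(a_e-a_e')\,\psi_p(e)\,\psi_q'(e)\,\big|\,\cF_e\big]^2\Big].
\end{equation}
We shall see that this is finite. Expressions of this type give the limiting variance of the effective conductance of a large sample \cite{BSW,DGO}. The damping rate is
\begin{equation}\label{def:gamma}
\gamma(\xi):=\frac{\pi\,|\xi|^{d+1}}{4(2\pi)^d\,\bar a^{3/2}}\int_{S^{d-1}}\fv\big(\xi/|\xi|,n\big)\,\dd n .
\end{equation}

\begin{theorem}\label{thm:main}
We have $\gamma(\xi)\asymp|\xi|^{d+1}$. There are a constant $c=c(d)>0$ and a positive function $\Omega$ such that, for all small $\xi\ne0$,
\begin{equation}\label{main}
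\sup_{0\le t\le|\xi|^{-d-1-c}}\bigg|\int e^{-\ii t\sqrt x}\,\mu_\xi(\dd x)-e^{-\ii t\Omega(\xi)-t\gamma(\xi)}\bigg|=O(|\xi|^c).
\end{equation}
Moreover, there is an even polynomial $P(\xi)=\bar a|\xi|^2+O(|\xi|^4)$ of degree at most $d+1$ such that
\begin{equation}\label{disp}
\Omega(\xi)^2=P(\xi)+O_\epsilon(|\xi|^{d+2-\epsilon})\qquad\text{for every }\epsilon>0 .
\end{equation}
\end{theorem}

Although Theorem \ref{thm:main} concerns the averaged wave, it also determines the size of the fluctuations. We write $m(D)$ for the multiplier with symbol $m$.

\begin{corollary}\label{cor:wave}
Let $f\in\ell^2(\Z^d)$ be a deterministic unit vector with $\hat f$ supported in $\{\omega\le|\xi|\le2\omega\}$, and let $u(t)=\cos(t\sqrt H)f$. There is $c>0$ such that, for $0\le t\le\omega^{-d-1-c}$,
\begin{equation}\label{variance}
\E\|u(t)-\E u(t)\|^2=\frac12\int\big(1-e^{-2t\gamma(\xi)}\big)|\hat f(\xi)|^2\frac{\dd\xi}{(2\pi)^d}+O(\omega^c).
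\end{equation}
If $\omega\to0$ and $t\omega^{d+1}\to0$, then $\E\|u(t)-\cos(t\Omega(D))f\|^2\to0$. If $t\le\omega^{-d-1+\alpha}$ for a fixed $\alpha>0$, the same holds with $\sqrt P$ in place of $\Omega$.
\end{corollary}

The method also bounds the localization length from below.

\begin{theorem}\label{thm:eig}
For every $\alpha\in(0,1)$ there is $c>0$ with the following property. Let $\Lambda$ be a cube of side $\omega^{-d-1+\alpha}$ and let $C>0$. For small $\omega$, with probability at least $1-\omega^C$, every normalized eigenfunction $u\in\ell^2(\Z^d)$ of $H$ with eigenvalue in $[\bar a\omega^2/2,2\bar a\omega^2]$ satisfies $\|\one_\Lambda u\|\le\omega^c$.
\end{theorem}

Some comments are in order.
\begin{enumerate}
\item The time $\omega^{-d-1}$ is sharp. By \eqref{variance}, when $t\omega^{d+1}$ is of order one no deterministic function approximates $u(t)$ in mean square.
\item The time interval in \eqref{main} extends beyond $1/\gamma(\xi)$ by a power of $|\xi|$. It therefore covers the whole exponential decay.
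\item The prefactor of $\gamma$ is not the one given by the Born approximation in $a-\E a$. The bare fields $p,q$ are replaced in \eqref{def:v} by the corrected fields $\psi_p,\psi_q$.
\item In $d=2$ we have $P(\xi)=\bar a|\xi|^2$, so the usual homogenized equation is valid up to $t=\omega^{-3+\alpha}$. In $d=3$ one quartic correction suffices up to $t=\omega^{-4+\alpha}$.
\item We do not describe the scattered part of the wave, and we do not optimize $c$.
\end{enumerate}

We now turn to earlier work. To our knowledge, the longest times reached at arbitrary contrast are those of Benoit and Gloria \cite{BG} and of Duerinckx, Gloria and Ruf \cite{DGR}. These papers work in $\R^d$ and use higher-order correctors. Their expansions also describe the oscillations of $\nabla u$, which we do not consider. Stationary correctors exist only up to order $d/2$, and the resulting time range is $t\ll\omega^{-d/2-1}$ in our units. By \eqref{variance}, scattering is not yet visible at such times. Duerinckx and Gloria \cite{DG} deduced from this theory a lower bound on the width of eigenfunctions, with an exponent of about $d/2+1$ in place of $d+1$.

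The scattering time has been reached when the disorder itself tends to zero. This was done by Erd\H os and Yau \cite{EY} for the Schr\"odinger equation and by Lukkarinen and Spohn \cite{LS} for a lattice with random masses. Black, Drogin and Hern\'andez \cite{BDH} recently gave a random matrix treatment of the weakly disordered Anderson model, from which we borrow two ideas; see Section \ref{sec:outline}. For the averaged static operator we refer to \cite{Bou,KL,DLP,CD}.

\subsection*{Conventions}
The small parameter is $\omega$. We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$, and $X\asymp Y$ if both $X\lesssim Y$ and $Y\lesssim X$. Constants may depend on $d$, on $\lambda$, on the law of $a_e$, and on the fixed exponents $\theta,\delta$ below. Unmarked norms are $\ell^2$ norms or operator norms on $\ell^2$.

\section{Outline of the proof}\label{sec:outline}
Let $G(z):=(H-z)^{-1}$ and $\Gamma(\xi):=2\sqrt{\bar a}\,|\xi|\gamma(\xi)$. We deduce Theorem \ref{thm:main} from the following statement. It says that $\mu_\xi$ is a Lorentzian of half-width $\Gamma\asymp\omega^{d+2}$, at a resolution finer than this width.

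\begin{theorem}\label{thm:res}
Fix $0<\theta\le1/200$ and $0<\delta\le\theta/(10d)$. Let $\omega=|\xi|$ be small and $\eta=\omega^{d+2+\theta}$. There is a real number $E_1=\bar a\omega^2(1+O(\omega^\delta))$ such that, for $z=E+\ii\eta$ with $|E-E_1|\le\omega^3/2$,
\[
\int\frac{\mu_\xi(\dd x)}{x-z}=\frac{1+O(\omega^{\delta/2})}{E_1-z-\ii\Gamma(\xi)} .
\]
\end{theorem}

Our stopping rule follows, and our use of exact means resembles, the work of He and Knowles \cite{HK} on an $N\times N$ Wigner matrix at resolution $\eta\ge N^{-1+\tau}$. They move exact expectations to the denominator of a Schwinger-Dyson equation, so that the remaining terms contain centred factors. One expansion gains only a small power of $N$. They therefore expand again and again, and stop as soon as a crude bound suffices. One outcome is that averaged quantities vary slowly with the energy, even at scales where the random ones do not. In our problem $\omega^{d+2}$ takes the place of $N^{-1}$.

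There is no small parameter in $H$, so the first step is to produce one. We sum exactly all scattering on scales below a length $L$ that is slightly shorter than the wavelength. This gives
\[
QG(z)Q+J\approx R:=(h-W)^{-1}.
\]
Here $Q$ is a smoothing operator and $J$ is a harmless multiplier. The multiplier $h$ contains the exact mean of the short-scale scattering, and $W$ is centred and has short range. The mean has to be kept exactly, because replacing it by $\bar a$ would cause an error much larger than $\Gamma$. The operator $W$ is smaller than the energy $\omega^2$ by a factor of about $\omega^{d/2}$.

In the second step we take $\eta_0=\omega^{d+2-\theta}$ and expand $R$ recursively in $W$. Each generation gains only $\omega^{\theta/4}$. After boundedly many generations, the trivial bound $\|R\|\lesssim1/\eta_0$ makes the remainder negligible. This controls all spectral projections of $H$ of width $\eta_0$ near $\bar a\omega^2$, which already yields Theorem \ref{thm:eig}.

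In the third step we pass to $\eta=\omega^{d+2+\theta}$, where the expansion no longer gains anything. The bounds on spectral projections survive with a small loss, and they imply that $R$ is concentrated near its diagonal in the probabilistic sense: its local entries are close to their means. We then obtain the Schwinger-Dyson equation
\[
(h-\Sigma)\,\E R\approx1,\qquad\Sigma=\E[W(\E R)W].
\]
Finally we show that $\Sigma$ is constant in $z$, up to $o(\Gamma)$, and has imaginary part close to $\Gamma$.

Two ideas in these steps are taken from \cite{BDH}. The first is to bound one generation by the noncommutative Khintchine inequality. The second is to pass below the scattering rate by combining restriction-type bounds on spectral projections with concentration of measure. The elimination of short scales is a form of the Schur complement formula.

Section \ref{sec:prelim} collects the tools and constructs $h$ and $W$. Section \ref{sec:res} proves Theorem \ref{thm:res} from two estimates, Propositions \ref{prop:medium} and \ref{prop:apriori}. Section \ref{sec:main} deduces Theorem \ref{thm:main} and Corollary \ref{cor:wave}. Proposition \ref{prop:apriori} and Theorem \ref{thm:eig} are proved in Section \ref{sec:hier}, and Proposition \ref{prop:medium} in Section \ref{sec:medium}.

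\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and tools}
Fix $\theta,\delta$ as in Theorem \ref{thm:res}. Choose any $L\asymp\omega^{-1+\delta}$ and set
\[
\ell:=L(\log L)^2,\qquad B:=\lceil1/\omega\rceil,\qquad w:=L^{-2-d/2}.
\]
Then $\ell=o(B)$ and
\begin{equation}\label{sizes}
\omega^{d+4}\lesssim w^2\lesssim\omega^{d+4-\theta/2},\qquad(B/L)^d\lesssim\omega^{-\theta/2}.
\end{equation}
We partition $\Z^d$ into cubes of side $B$, called \emph{blocks}. An edge $(x,i)$ belongs to the block of $x$. For a block $X$, let $X^{(j)}$ be the concentric cube made of $(2j+1)^d$ blocks.

A quantity is \emph{negligible} if it is $O(\omega^C)$ for every $C$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\epsilon>0$ the probability that $|X|>\omega^{-\epsilon}Y$ is negligible, uniformly in all parameters. Such bounds survive a union over $\omega^{-O(1)}$ events. Our random variables are surely $\omega^{-O(1)}$, so $X\prec Y$ is equivalent to $\|X\|_{L^p}\le C_{p,\epsilon}\,\omega^{-\epsilon}Y$ for all $p,\epsilon$ when $Y\ge\omega^{O(1)}$ is deterministic.

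Let $\Delta:=\nabla^*\nabla\ge0$ and $\sigma:=1-a\in[0,1-\lambda]$. Scalar multipliers act on edge fields componentwise and commute with $\nabla$. Let $\Pi$ be the orthogonal projection onto the closure of the gradients in $\ell^2$ of the edges. Let $\Pi_a:=\nabla H^{-1}\nabla^*$ be the bounded symmetric operator $(1-\Pi\sigma)^{-1}\Pi$. Its kernel is the mixed second gradient of the Green function of $H$.

We use three published inequalities.

\begin{lemma}\label{lem:tools}
Let $2\le p<\infty$.
\begin{enumerate}
\item[(i)] \emph{\cite[Lemma 1 and Theorem 1]{MO}} We have $\|\Pi_a(e,e')\|_{L^p}\le C_p(1+|e-e'|)^{-d}$.
\item[(ii)] \emph{\cite{BBLM}} Let $Z$ be a function of independent variables, and let $Z^j$ be obtained by resampling the $j$th one. Then $\|Z-\E Z\|_{L^p}\le C_p\|(\sum_j|Z-Z^j|^2)^{1/2}\|_{L^p}$.
\item[(iii)] \emph{(\cite{LP} and symmetrization)} For independent centred random matrices $Y_j$ and the Schatten norm $\|\cdot\|_{S_p}$,
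\[
\E\Big\|\sum_jY_j\Big\|_{S_p}^p\le C_p\,\E\Big\|\Big(\sum_jY_jY_j^*\Big)^{1/2}\Big\|_{S_p}^p+C_p\,\E\Big\|\Big(\sum_jY_j^*Y_j\Big)^{1/2}\Big\|_{S_p}^p .
\]
\end{enumerate}
\end{lemma}

We also use the standard bounds on the kernel $p_s$ of $e^{-s\Delta}$. For $j=0,1,2$,
\begin{equation}\label{heat}
\|\nabla^jp_s\|_\infty\lesssim(1+s)^{-(d+j)/2},\qquad\sum_x|\nabla^jp_s(x)|\,e^{|x|/\sqrt{1+s}}\lesssim(1+s)^{-j/2}.
\end{equation}

\subsection{The effective operator}
For $|z|\le L^{-2}$ set
\[
Q:=e^{-L^2(\Delta-z)/2},\qquad J:=\int_0^{L^2}e^{-s(\Delta-z)}\,\dd s,\qquad K:=\nabla J\nabla^* .
\]
Thus $(\Delta-z)J=1-Q^2$, $\|Q\|\lesssim1$ and $\|J\|\lesssim L^2$. A subscript $0$ on $Q$, $K$ or $A$ means $z=0$. We have $K_0=\Pi(1-Q_0^2)$, so that $0\le K_0\le1$. Integrating \eqref{heat} over $s$ gives, for $|\nu|\le1/(4L)$,
\begin{equation}\label{Kbounds}
\sum_x|K(x)-K_0(x)|\,e^{|x|/(2L)}\lesssim|z|L^2,\qquad\sum_x|K(x)|\,|e^{\nu\cdot x}-1|\lesssim|\nu|L .
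\end{equation}
Hence, for a small constant $c$ and $|z|\le cL^{-2}$, the operators
\[
A:=(1-K\sigma)^{-1},\qquad T:=\sigma A,\qquad U:=QTQ
\]
are given by convergent Neumann series. They have norm $O(1)$, also after conjugation by $e^{\nu\cdot x}$ with $|\nu|\le c/L$. In particular, the kernels of $A$, $AQ$ and $U$ are $O(e^{-c|e-e'|/L})$ in every environment. The operators $T$ and $U$ are analytic in $z$, equal to their transposes, and real for real $z$. For any two environments,
\begin{equation}\label{Tdiff}
T-T'=A^\top(\sigma-\sigma')A' .
\end{equation}

We now localize $U$. For $|e-e'|\le\ell$, let $\tilde U(e,e')$ be the conditional expectation of $U(e,e')$ given the conductances within distance $\ell$ of $e$ or $e'$. Otherwise let $\tilde U(e,e')=0$. By \eqref{Tdiff} and the kernel bounds, $\|U-\tilde U\|$ is negligible in every environment. Define
\[
h:=\Delta-z-\nabla^*(\E U)\nabla,\qquad V:=\tilde U-\E\tilde U,\qquad W:=\nabla^*V\nabla .
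\]
Then $h$ is a multiplier, with symbol $h(k,z)$. The operator $W$ is centred, stationary and equal to its transpose. The entry $W(x,y)$ vanishes unless $|x-y|\lesssim\ell$, and it depends only on the conductances within distance $O(\ell)$ of $x$. In particular, $W_X:=\one_XW$ equals $\one_XW\one_{X^{(1)}}$, and $W_X,W_Y$ are independent unless the blocks $X,Y$ touch.

For a multiplier $m$, the operator $\cS_z[m]:=\E[WmW]$ is a multiplier of range $O(\ell)$. Its symbol is
\begin{equation}\label{defC}
\cS_z[m](\xi)=\int\cC_z(\xi,k)\,m(k)\frac{\dd k}{(2\pi)^d},\qquad
\cC_z(\xi,k):=\sum_{y,y',x}\E[W(0,y)W(y',x)]\,e^{\ii k\cdot(y-y')+\ii\xi\cdot x}.
\end{equation}
Only $|y|,|y'|,|x|\lesssim\ell$ contribute to the sum. For real $z$ and real $m$ the operator $\cS_z[m]$ is self-adjoint, so $\cC_z$ is real for real $z$.

The next proposition contains all that we need from homogenization theory. It is proved in Section \ref{sec:medium}.

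\begin{proposition}\label{prop:medium}
\begin{enumerate}
\item[(i)] For $|z|\le\omega^{2-\delta}$ we have $V(e,e')\prec L^{-3d/2}$ and $W(x,y)\prec L^{-3d/2-2}$.
\item[(ii)] The symbol of $\E U$ at $k=0$, $z=0$ is $(1-\bar a)\,\mathrm{Id}+O_\prec(L^{-d/2})$.
\item[(iii)] For $|\xi|,|k|\lesssim\omega$ and $|z|\lesssim\omega^2$ we have $\cC_z(\xi,k)=\fv(\xi,k)+O_\prec(\omega^{4+\delta})$.
\item[(iv)] The form $\fv$ is finite, and $\fv(p,p)>0$ for $p\ne0$.
\end{enumerate}
\end{proposition}

Since $\fv$ is a nonnegative polynomial, (iv) gives $\gamma(\xi)\asymp|\xi|^{d+1}$. From (i) and the range of $W$ we obtain, for $|z|\le\omega^{2-\delta}$,
\begin{equation}\label{Wbounds}
\|W_X\|\prec w,\qquad\|W_X\|_{S_2}\prec w(B/L)^{d/2},\qquad\cC_z\prec L^{-4},\qquad\nabla_k\cC_z\prec L^{-3}.
\end{equation}
Moreover, $\cS_z[m]$ is the sum of $\E[\one_XWmW\one_Y]$ over pairs of touching blocks. Therefore
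\begin{equation}\label{Sbound}
\sup_\xi|\cS_z[m](\xi)|\prec w^2\,\|\one_{X^{(2)}}m\one_{X^{(2)}}\| .
\end{equation}

\begin{lemma}\label{lem:h}
For real $k$ and $|z|\lesssim\omega^2$ we have $h(k,0)\ge\lambda\Delta(k)$ and $h(k,z)=h(k,0)+O(|z|)$, and $h(k,z)$ is real if $z$ is. For complex $k,z$ with $|k|\lesssim\omega$ and $|z|\lesssim\omega^2$,
\begin{equation}\label{hlocal}
h(k,z)=\bar a\sum_jk_j^2-z+O(\omega^{2+\delta}),\qquad\partial_zh(k,z)=-1+O(\omega^{2\delta}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa=1-\lambda$. At $z=0$ we have $T=(\sigma^{-1}-K_0)^{-1}\le(\kappa^{-1}-K_0)^{-1}$; if $\sigma$ has zeros this holds by continuity. On gradients $K_0=1-Q_0^2$. Hence
\[
\nabla^*U\nabla\le\Delta\,\frac{Q_0^2}{\kappa^{-1}-1+Q_0^2}\le\kappa\Delta ,
\]
which is the first claim. For real $k$ and $|z|\le cL^{-2}$, the symbol of $\E U$ is $O(e^{-L^2\Delta(k)})$. Cauchy's estimate gives $\partial_z(h+z)=O(L^2\Delta e^{-L^2\Delta})=O(1)$, which is the second claim. Finally, the symbol of $\E U$ is analytic and bounded for $|k|\le c/L$, $|z|\le cL^{-2}$. Since $\omega L\asymp\omega^\delta$, \eqref{hlocal} follows from Cauchy's estimate and Proposition \ref{prop:medium}(ii).
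\end{proof}

Let $I:=[\bar a\omega^2/2,2\bar a\omega^2]$. Fix a cutoff $\chi(k)=\chi_1(|k|/\omega)$, where $0\le\chi_1\le1$ is smooth, is supported in $[1/2,3]$, and equals one on $[3/5,2]$. From now on $z=E+\ii\eta$ with $E\in I$ and $\omega^{d+2+\theta}\le\eta\le\omega^3$. Lemma \ref{lem:h} gives
\begin{equation}\label{hsize}
|h(k,z)|\asymp|h(k,E)|+\eta\quad\text{for all }k,\qquad|h(k,E)|\gtrsim\omega^2\quad\text{if }\chi(k)\ne1 .
\end{equation}
By Cauchy's estimate, on bounded sets the function $s\mapsto\omega^{-2}h(\omega s,E)$ differs from $\bar a|s|^2-E/\omega^2$ by $O(\omega^\delta)$ in every $C^n$ norm.

\begin{lemma}\label{lem:R}
The operators $M:=h^{-1}$ and $R:=(h-W)^{-1}$ exist and have norm $O(1/\eta)$. In every environment,
\begin{equation}\label{RG}
R=QG(z)Q+J+\text{an operator of negligible norm},
\end{equation}
and
\begin{equation}\label{CT}
|R(x,y)|+|M(x,y)|\lesssim\eta^{-1}\exp\big(-\omega^{2d+4}|x-y|\big).
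\end{equation}
\end{lemma}

\begin{proof}
Put $\mathcal V=\nabla^*\sigma\nabla$ and $\mathcal T=\nabla^*T\nabla$. Then $(\Delta-z)G=1+\mathcal VG$ and $\mathcal T(1-J\mathcal V)=\mathcal V$. For $R^\circ=QGQ+J$ we find
\begin{align*}
(\Delta-z)R^\circ&=1+Q\mathcal VGQ,\\
Q\mathcal TQR^\circ&=Q\mathcal T(Q^2G+J)Q=Q\mathcal T(1-J\mathcal V)GQ=Q\mathcal VGQ .
\end{align*}
So $R^\circ$ is a right inverse of $\Delta-z-\nabla^*U\nabla$, and by transposition also a left inverse. This operator differs negligibly from $h-W$, and $\|R^\circ\|\lesssim1/\eta$. This proves the claims on the norm of $R$ and \eqref{RG}. The bound on $\|M\|$ is \eqref{hsize}.

The kernels of $h$ and $W$ are $O(e^{-c|x-y|/L})$. Conjugation by $e^{\nu\cdot x}$ with $|\nu|\le c/L$ thus changes them by $O(|\nu|L^{d+1})$ in norm. This is $o(\eta)$ for $|\nu|=\omega^{2d+4}$, and \eqref{CT} follows.
\end{proof}

\section{The averaged Green function: proof of Theorem \ref{thm:res}}\label{sec:res}
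Let $\omega=|\xi|$. By \eqref{hlocal} the equation $h(\xi,E_0)=0$ has a unique solution $E_0\in I$, and $E_0=\bar a\omega^2(1+O(\omega^\delta))$. In this section
\begin{equation}\label{window}
z=E+\ii\eta,\qquad\eta=\omega^{d+2+\theta},\qquad|E-E_0|\le\omega^3 .
\end{equation}
We rely on the following estimate, which is proved in Section \ref{sec:hier}.

\begin{proposition}\label{prop:apriori}
Assume \eqref{window}. For every block $X$ we have $\|\one_{X^{(4)}}R\one_{X^{(4)}}\|\prec\omega^{-2-2\theta}$. For deterministic unit vectors $f,g$ supported in $X^{(4)}$ we have $\Var\langle f,Rg\rangle\lesssim\omega^{-4+1/5}$.
\end{proposition}

Define the multipliers $\bar R:=\E R$ and $\Sigma:=\cS_z[\bar R]$. Their symbols are continuous. By \eqref{Sbound}, \eqref{sizes} and Proposition \ref{prop:apriori}, and then by Bernstein's inequality for trigonometric polynomials of degree $O(\ell)$,
\begin{equation}\label{Sigmasize}
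|\Sigma(k)|\lesssim\omega^{d+2-3\theta},\qquad|\nabla_k\Sigma(k)|\lesssim\omega^{d+1-3\theta}.
\end{equation}

\subsection{The Schwinger-Dyson equation}

\begin{lemma}\label{lem:SD}
Uniformly in $k$, we have $(h(k,z)-\Sigma(k))\,\bar R(k)=1+O(\omega^{1/12})$.
\end{lemma}

\begin{proof}
We start from $h\bar R=1+\sum_X\E[W_XR]$ and fix a block $X$. We obtain two further environments from the original one, by independent resamplings. In the primed one the conductances in $X^{(1)}$ are resampled. In the doubly primed one those in $X^{(3)}$ are resampled.

Then $W_X$ is independent of $(W',R')$. The difference $W-W'$ is supported in $X^{(2)}\times X^{(2)}$, and the pair $(W_X,W-W')$ is independent of $R''$. The differences $W-W''$ and $W'-W''$ are supported in $X^{(4)}\times X^{(4)}$.

Since $W_X$ is centred, the resolvent identity gives
\[
\E[W_XR]=\E[W_X(R-R')]=\E[W_XR'(W-W')R].
\]
We replace $R'$, and then $R$, by $R''$. The result is
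\[
\E[W_XR]=\E[W_X\bar R(W-W')]\,\bar R+\E[\mathcal E_1+\mathcal E_2+\mathcal E_3],
\]
where
\begin{align*}
\mathcal E_1&=W_XR''(W'-W'')R'(W-W')R,\\
\mathcal E_2&=W_XR''(W-W')R''(W-W'')R,\\
\mathcal E_3&=W_X(R''-\bar R)(W-W')R'' .
\end{align*}
As $\E[W_X\bar RW']=0$, the first terms sum over $X$ to $\Sigma\bar R$.

Let $f,g$ be deterministic unit vectors and put $r_X:=(\E\|\one_{X^{(4)}}Rg\|^2)^{1/2}$. All three environments have the same law. By \eqref{Wbounds}, Proposition \ref{prop:apriori} and the Cauchy-Schwarz inequality,
\[
|\E\langle f,(\mathcal E_1+\mathcal E_2)g\rangle|\prec w^3\omega^{-4-4\theta}\,\|\one_Xf\|\,r_X .
\]
For $\mathcal E_3$ we condition on $(W_X,W-W')$. We apply the variance bound of Proposition \ref{prop:apriori} to the vectors $W_X^*f$ and $(W-W')\delta_y$, and sum over $y$. This yields
\[
\E\big\|(W-W')^*(R''-\bar R)^*W_X^*f\big\|^2\lesssim\omega^{-4+1/5}\,\E\big[\|W_X^*f\|^2\|W-W'\|_{S_2}^2\big].
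\]
Hence $|\E\langle f,\mathcal E_3g\rangle|\prec w^2(B/L)^{d/2}\omega^{-2+1/10}\|\one_Xf\|\,r_X$.

Now $\sum_X\|\one_Xf\|\,r_X\lesssim(\E\|Rg\|^2)^{1/2}\lesssim1/\eta$. With \eqref{sizes} we conclude that
\[
\|(h-\Sigma)\bar R-1\|\prec\omega^{d/2-6\theta}+\omega^{1/10-2\theta}.
\]
Since $1/10-2\theta>1/12$, the lemma follows.
\end{proof}

\subsection{The self-energy}
Put $h_0(k):=h(k,E_0)$, and define the number
\[
\Sigma_*:=\int\frac{\cC_{E_0}(\xi,k)}{h_0(k)-\ii0}\,\frac{\dd k}{(2\pi)^d},
\]
which does not depend on $z$.

\begin{lemma}\label{lem:Sigma}
Under \eqref{window},
\[
\Sigma(\xi)=\Sigma_*+O(\omega^{d+2+1/15}),\qquad|\Sigma_*|\lesssim\omega^{d+2-\theta},\qquad\im\Sigma_*=\Gamma(\xi)(1+O(\omega^{\delta/2})).
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Keep $\bar R$ fixed. The function $z'\mapsto\cS_{z'}[\bar R](\xi)$ is analytic on $|z'|\le\omega^{2-\delta}$, where it is $O(\omega^{d+2-3\theta})$ by \eqref{Sbound}. Cauchy's estimate gives
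\[
\Sigma(\xi)=\cS_{E_0}[\bar R](\xi)+O(\omega^{d+3-3\theta}).
\]
Set $F(k):=h(k,z)-\Sigma(k)$, so that $\bar R=(1+O(\omega^{1/12}))/F$. By Lemma \ref{lem:h}, \eqref{Sigmasize} and $d\ge2$,
\begin{equation}\label{Fh}
F-h_0=O(\omega^3)\quad\text{everywhere},\qquad\nabla(F-h_0)=O(\omega^2)\quad\text{on }\operatorname{supp}\chi .
\end{equation}
We split $\bar R=(1-\chi)\bar R+\chi\bar R$.

\emph{Step 2.} By \eqref{hsize} and \eqref{Fh}, we have $(1-\chi)/h_0=O(\omega^{-2})$ and $(1-\chi)(\bar R-1/h_0)=O(\omega^{-2+1/12})$. By \eqref{Sbound}, this part contributes $O_\prec(w^2\omega^{-2})$ to $\Sigma_*$. It contributes $O_\prec(w^2\omega^{-2+1/12})$ to $\cS_{E_0}[\bar R](\xi)-\Sigma_*$.

\emph{Step 3.} On the support of $\chi$ we integrate along rays $k=rn$, using $u=h_0(rn)/\omega^2$ as coordinate. By \eqref{Wbounds}, the contribution of a ray to \eqref{defC} is
\[
L^{-4}\omega^{d-2}\int\Psi(u)\,\omega^2\bar R\,\dd u ,
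\]
where $\Psi$ is Lipschitz with bounded support and $\|\Psi\|_\infty+\|\Psi'\|_\infty\prec1$.

By \eqref{Fh}, $F/\omega^2=u+\beta(u)$ with $|\beta|+|\beta'|\lesssim\omega$. Let $u_*=O(\omega)$ be the zero of $u+\re\beta(u)$, and let $b=-\im\beta(u_*)=O(\omega)$. Then $F/\omega^2=(u-u_*-\ii b)(1+O(\omega))$, and so
\begin{equation}\label{ray}
\omega^2\bar R=\frac{1+O(\omega^{1/12})}{u-u_*-\ii b}.
\end{equation}

We need the sign of $b$. For $|k|\lesssim\omega$, \eqref{RG} gives
\begin{equation}\label{RbarG}
\int\frac{\mu_k(\dd x)}{x-z}=(1+O(\omega^{2\delta}))\bar R(k)+O(L^2).
\end{equation}
At $u=u_*$ we have $|\bar R|\gtrsim\omega^{-3}\gg L^2$, so the right-hand side of \eqref{RbarG} is $(1+o(1))\,\ii/(b\omega^2)$. The left-hand side has positive imaginary part and modulus at most $1/\eta$. Hence $b>0$ and $b\gtrsim\eta/\omega^2$.

It follows that the error term in \eqref{ray} contributes $O_\prec(\omega^{1/12})$ to $\int\Psi\,\omega^2\bar R\,\dd u$. The Cauchy transform of a compactly supported Lipschitz function is bounded and H\"older-$\frac12$ continuous on the closed upper half-plane. Therefore
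\[
\int\Psi(u)\,\omega^2\bar R\,\dd u=\int\frac{\Psi(u)}{u-\ii0}\,\dd u+O_\prec(\omega^{1/12}),
\]
and the integral on the right is $O_\prec(1)$. Since $L^{-4}\omega^d\lesssim w^2$, this part obeys the same two bounds as in Step 2. Together with \eqref{sizes}, this proves the first two claims.

\emph{Step 4.} Both $\cC_{E_0}$ and $h_0$ are real. So $\im\Sigma_*$ is $\pi(2\pi)^{-d}$ times the integral of $\cC_{E_0}(\xi,\cdot)$ over $\{h_0=0\}$ with respect to $\dd S/|\nabla h_0|$. On that surface $|k|=\omega(1+O(\omega^\delta))$ and $\partial_rh_0=2\bar a\omega(1+O(\omega^\delta))$. Proposition \ref{prop:medium}(iii) gives
\[
\im\Sigma_*=\frac{\pi\,\omega^{d+2}}{2\bar a(2\pi)^d}\bigg(\int_{S^{d-1}}\fv(\xi/\omega,n)\,\dd n+O_\prec(\omega^\delta)\bigg).
\]
The main term is $\Gamma(\xi)\asymp\omega^{d+2}$.
\end{proof}

\subsection{Conclusion}
Define $E_1\in I$ by $h(\xi,E_1)=\re\Sigma_*$. By \eqref{hlocal} and Lemma \ref{lem:Sigma},
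\begin{equation}\label{E1E0}
|E_1-E_0|\lesssim\omega^{d+2-\theta}.
\end{equation}
So $|E-E_1|\le\omega^3/2$ implies \eqref{window}. The same two results give
\[
h(\xi,z)-\Sigma(\xi)=(E_1-z)(1+O(\omega^{2\delta}))-\ii\Gamma+O(\omega^{\delta/2}\Gamma)=(E_1-z-\ii\Gamma)(1+O(\omega^{\delta/2})).
\]
We insert this into Lemma \ref{lem:SD} and use \eqref{RbarG}. The term $O(L^2)$ can be absorbed, because $L^2|E_1-z-\ii\Gamma|\lesssim\omega$. This proves Theorem \ref{thm:res}.\qed

\section{Long-time behaviour: proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Damping}
Let $\mathcal P_s$ be the centred Cauchy law of half-width $s$. The density of $\mu_\xi*\mathcal P_\eta$ at $E$ is $\pi^{-1}\im\int(x-z)^{-1}\mu_\xi(\dd x)$. By Theorem \ref{thm:res}, its $L^1$ distance on $|E-E_1|\le\omega^3/2$ from the density of $\delta_{E_1}*\mathcal P_{\Gamma+\eta}$ is $O(\omega^{\delta/2}|\log\omega|)$. The latter law has mass $1-O(\omega)$ on this interval, and both are probability measures. Hence
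\[
\|\mu_\xi*\mathcal P_\eta-\delta_{E_1}*\mathcal P_{\Gamma+\eta}\|_{\mathrm{TV}}\lesssim\omega^{\delta/3}.
\]
Taking Fourier transforms, we obtain for $0\le s\le1/\eta$
\begin{equation}\label{char}
\int e^{-\ii s(x-E_1)}\mu_\xi(\dd x)=e^{-\Gamma s}+O(\omega^{\delta/3}).
\end{equation}
Since $\mathcal P_\eta$ is symmetric, we also obtain for $r>0$
\begin{equation}\label{tail}
\mu_\xi(|x-E_1|>r)\le2(\mu_\xi*\mathcal P_\eta)(|x-E_1|>r)\lesssim\omega^{\delta/3}+\Gamma/r .
\end{equation}

Now choose $\theta=1/200$, $\delta=\theta/(10d)$ and $L=|\xi|^{-1+\delta}$, and define $\Omega(\xi):=\sqrt{E_1}$. Let $t\le\omega^{-d-1-\theta/2}$. For $|x-E_1|\le\omega^{d+2-\theta}$, Taylor's formula gives
\[
t\sqrt x=t\Omega+\frac t{2\Omega}(x-E_1)+O(\omega^{d-3\theta}).
\]
By \eqref{tail}, the other values of $x$ carry mass $O(\omega^{\delta/3})$. We apply \eqref{char} with $s=t/(2\Omega)$. Since $\Gamma s=t\gamma(1+O(\omega^\delta))$, this gives \eqref{main} with $c=\delta/3$.

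\subsection{The dispersion relation}
By \eqref{tail}, more than half of the mass of $\mu_\xi$ lies within $O(\omega^{d+2})$ of $E_1$. So different choices of $\theta,\delta,L$ change $E_1$ only by $O(\omega^{d+2})$. Fix an arbitrarily small $\theta$, put $\delta=\theta/(10d)$, and write $E_L(\xi)$ for $E_0$. By \eqref{E1E0},
\begin{equation}\label{OmegaEL}
\Omega(\xi)^2=E_L(\xi)+O(|\xi|^{d+2-\theta})\qquad\text{if }|\xi|\asymp\omega_L:=L^{-1/(1-\delta)}.
\end{equation}

On a fixed complex polydisc, the function $L^2h(s/L,y/L^2)$ is analytic and equals $-y+O(|s|^2)$. By Rouch\'e's theorem and the implicit function theorem, $E_L$ extends analytically to $|\xi|\le c/L$, where it is $O(L^{-2})$. Let $P_L$ be its Taylor polynomial of degree $\lceil(d+2)/\delta\rceil$. Then $E_L-P_L=O(\omega_L^{d+2})$ for $|\xi|\lesssim\omega_L$.

Applying \eqref{OmegaEL} to $L$ and to $2L$, we find $P_L-P_{2L}=O(\omega_L^{d+2-\theta})$ on $\omega_L\le|\xi|\le4\omega_L$. All norms on polynomials of bounded degree are equivalent. So the coefficients of degree $j$ of $P_L-P_{2L}$ are $O(\omega_L^{d+2-\theta-j})$.

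We sum these bounds over dyadic $L$. For $j\le d+1$, the coefficients of $P_L$ converge as $L\to\infty$, with error $O(\omega_L^{d+2-\theta-j})$. Let $P$ be the polynomial formed by the limits. For $j\ge d+2$, the coefficients of $P_L$ are themselves $O(\omega_L^{d+2-\theta-j})$. Thus $\Omega^2=P+O(|\xi|^{d+2-\theta})$.

This relation determines $P$, which therefore does not depend on $\theta$. It is even because $\mu_{-\xi}=\mu_\xi$. Its lowest term is $\bar a|\xi|^2$ because $E_1=\bar a\omega^2(1+o(1))$. This proves \eqref{disp} and Theorem \ref{thm:main}.\qed

\begin{proof}[Proof of Corollary \ref{cor:wave}]
By \eqref{main}, the symbol of $\E\cos(t\sqrt H)$ is $e^{-t\gamma}\cos t\Omega+O(\omega^c)$. After decreasing $c$ we may also apply \eqref{main} at time $2t$. So the symbol of $\E\cos^2(t\sqrt H)$ is $\frac12(1+e^{-2t\gamma}\cos2t\Omega)+O(\omega^c)$. Subtracting the square of the first symbol from the second gives $\frac12(1-e^{-2t\gamma})+O(\omega^c)$, which proves \eqref{variance}.

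If $t\omega^{d+1}\to0$, then $t\gamma\to0$, and the second claim follows. If $t\le\omega^{-d-1+\alpha}$, then \eqref{disp} gives $t|\Omega-\sqrt P|\lesssim\omega^{\alpha/2}$, and the third claim follows.
\end{proof}

\section{Estimates on the Green function: proof of Proposition \ref{prop:apriori}}\label{sec:hier}
Put $\eta_0:=\omega^{d+2-\theta}$. For $E\in I$, let $N=N_E$ be the multiplier with symbol $(|h(k,E)|+\eta_0)^{-1}$. At $z=E+\ii\eta_0$, \eqref{hsize} gives
\begin{equation}\label{MN}
M=N^{1/2}\Theta N^{1/2}\qquad\text{with }\|\Theta\|\lesssim1 .
\end{equation}

\subsection{One generation}

\begin{lemma}\label{lem:N}
If $S$ is a union of $n$ blocks, then $\|\one_SN\one_S\|\prec\omega^{-2}n^{1-1/(2d)}$. If $S$ is a cube of side $r\ge1/\omega$, then $\|\one_SN\one_S\|\prec r/\omega$.
\end{lemma}

\begin{proof}
By \eqref{hsize}, $(1-\chi)N$ has norm $O(\omega^{-2})$, so it suffices to consider $\chi N$. After rescaling by $\omega$, the level sets of $h(\cdot,E)$ that meet the support of $\chi$ are smoothly close to spheres. The coarea formula and stationary phase \cite[Chapter VIII]{Ste} bound the kernel of $\chi N$ by
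\[
C\omega^{d-2}(1+\omega|x|)^{-(d-1)/2}\int_{|s|\lesssim\omega^2}\frac{\dd s}{|s|+\eta_0}\prec\omega^{d-2}(1+\omega|x|)^{-1/2}.
\]
The first claim now follows from Schur's test.

For the second claim, cover the support of $\chi$ by the $d$ sets on which $|\partial_jh|\gtrsim\omega$. On the ball $|k|\le3\omega$ the function $h(\cdot,E)$ is convex. So, along any line in direction $j$, the integral of $\chi N$ over the $j$th set is $O(|\log\omega|/\omega)$. If $g$ is supported in $S$, then on each such line $\sup|\hat g|^2\lesssim r\int|\hat g|^2\,\dd k_j$. Integrating over the other coordinates gives $\langle g,\chi Ng\rangle\prec(r/\omega)\|g\|^2$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $\Lambda'$ be a union of $\omega^{-O(1)}$ blocks, and let $z=E+\ii\eta_0$ with $E\in I$. Then
\[
\|N^{1/2}\one_{\Lambda'}WN^{1/2}\|\prec\omega^{\theta/4}.
\]
\end{lemma}

\begin{proof}
The operator is the sum of $Y_X=N^{1/2}W_XN^{1/2}$ over the blocks $X\subset\Lambda'$. We divide the blocks into $2^d$ classes according to the parities of their coordinates. Within one class the $Y_X$ are independent and centred. By \eqref{Wbounds} and Lemma \ref{lem:N}, for any $\epsilon>0$ the operator inequalities
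\[
Y_XY_X^*+Y_X^*Y_X\le\omega^{-\epsilon}w^2\omega^{-2}\,N^{1/2}\one_{X^{(1)}}N^{1/2}
\]
hold for all $X$, outside an event of negligible probability. Summing over $X$ and using $\|N\|\le1/\eta_0$, we get
\[
\Big\|\sum_X(Y_XY_X^*+Y_X^*Y_X)\Big\|\prec\frac{w^2}{\omega^2\eta_0}\lesssim\omega^{\theta/2}.
\]
The $Y_X$ act on a fixed subspace of dimension $\omega^{-O(1)}$. So the claim follows from Lemma \ref{lem:tools}(iii) with $p$ arbitrarily large.
\end{proof}

\subsection{The recursion and the stopping rule}

\begin{lemma}\label{lem:proj}
Let $\Lambda$ be a cube of side $\asymp\omega^{-2d-5}$ made of blocks, and let $E\in I$. Outside an event of negligible probability, every $g$ supported in $\Lambda$ satisfies
\[
\big\|\one_{[E-\eta_0,E+\eta_0]}(H)\,Q_0g\big\|^2\lesssim\eta_0\big(\langle g,N_Eg\rangle+\omega^{-2}\|g\|^2\big).
\]
\end{lemma}

\begin{proof}
Let $z=E+\ii\eta_0$ and $\|g\|=1$. We apply the identity $R=M+RWM$ to its own last term, $n$ times in all:
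\[
Rg=\sum_{j<n}M(WM)^jg+R(WM)^ng .
\]
The depth $n$ will not depend on $\omega$. Let $\Lambda'$ be the concentric cube with three times the side of $\Lambda$. By \eqref{CT} and the range of $W$, we may replace every $W$ in this formula by $\one_{\Lambda'}W$, with a negligible error that is uniform in $g$.

Put $\mathcal Y:=N^{1/2}\one_{\Lambda'}WN^{1/2}\Theta$. By Lemma \ref{lem:step}, $\|\mathcal Y\|\le\omega^{\theta/5}$ outside an event of negligible probability. By \eqref{MN}, the $j$th generation is $N^{1/2}\Theta\mathcal Y^jN^{1/2}g$. Its inner product with $g$ is $O(\omega^{j\theta/5}\langle g,Ng\rangle)$.

The remainder is $RN^{-1/2}\mathcal Y^nN^{1/2}g$. Here we use only the crude bounds $\|R\|\lesssim1/\eta_0$ and $\|N^{-1/2}\|\lesssim1$, which show that its norm is $O(\eta_0^{-3/2}\omega^{n\theta/5})$. We stop at the first $n$ with $n\theta/5\ge2(d+2)$. The remainder is then $O(1)$, and
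\[
|\langle g,Rg\rangle|\lesssim\langle g,Ng\rangle+1 .
\]
Since $Q=e^{L^2z/2}Q_0$, \eqref{RG} yields
\[
|\langle Q_0g,G(z)Q_0g\rangle|\lesssim\langle g,Ng\rangle+L^2 .
\]
The claim follows from $\one_{[E-\eta_0,E+\eta_0]}(H)\le2\eta_0\im G(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eig}]
Take $\theta=\min\{\alpha/2,1/200\}$ and $\delta=\theta/(10d)$. Cover $I$ by $\omega^{-O(1)}$ intervals of half-length $\eta_0$ centred in $I$. We apply Lemma \ref{lem:proj} to all of them, for a large cube that contains the given cube $\Lambda$.

Let $u$ be an eigenfunction as in the theorem, and let $g$ be a unit vector supported in $\Lambda$. The second bound of Lemma \ref{lem:N}, with $r=\omega^{-d-1+\alpha}$, gives
\[
|\langle g,Q_0u\rangle|^2\prec\eta_0\,r/\omega\le\omega^{\alpha/2},
\]
simultaneously for all $u$ and $g$. Also
\[
\|u-Q_0u\|^2\le L^2\langle u,\Delta u\rangle\le\lambda^{-1}L^2\langle u,Hu\rangle\lesssim\omega^{2\delta}.
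\]
The theorem follows with $c=\delta/2$.
\end{proof}

\subsection{Below the scattering rate}
We now prove Proposition \ref{prop:apriori}. Let $z$ be as in \eqref{window}, and let $\Lambda$ be a cube as in Lemma \ref{lem:proj}, centred at $X$. We apply that lemma to the $\omega^{-O(1)}$ energies in $(E+\eta_0\Z)\cap I$.

The spectral intervals within distance $O(\eta_0)$ of $E$ contribute to $|G(z)|$ with weight at most $1/\eta$. The $j$th interval has weight $O(1/(j\eta_0))$. The part of the spectrum that is not covered has weight $O(\omega^{-2})$. Since $\eta_0/\eta=\omega^{-2\theta}$, Lemma \ref{lem:N} gives
\begin{equation}\label{absG}
\big\||G(z)|^{1/2}Q_0\one_S\big\|^2\prec\omega^{-2-2\theta}n^{1-1/(2d)}.
\end{equation}
This holds simultaneously for all $n$ and all unions $S\subset\Lambda$ of $n$ blocks, because the exceptional event in Lemma \ref{lem:proj} does not depend on $g$. With \eqref{RG} we get, again simultaneously in $S$,
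\begin{equation}\label{RS}
\|\one_SR\one_{X^{(4)}}\|\prec\omega^{-2-2\theta}n^{1/2-1/(4d)}.
\end{equation}
The choice $S=X^{(4)}$ proves the first claim of the proposition.

Let $g$ be a unit vector supported in $X^{(4)}$, and put $b_Y:=\omega^2\|\one_YRg\|$. Arrange the $b_Y$ with $Y\subset\Lambda$ in decreasing order $b_1\ge b_2\ge\dots$. Applying \eqref{RS} to the $n$ largest of them gives
\[
b_n^2\prec\omega^{-4\theta}n^{-1/(2d)}.
\]
Moreover, $|G(z)|^2\le|G(z)|/\eta$ and \eqref{absG} give $\sum_nb_n^2\prec\omega^{-d-3\theta}$. We split the sum of fourth powers at $n_*=\lceil\omega^{-d/2}\rceil$:
\begin{equation}\label{l4}
\sum_nb_n^4\le n_*b_1^4+b_{n_*}^2\sum_nb_n^2\prec\omega^{-d/2-8\theta}+\omega^{-d+1/4-7\theta}\lesssim\omega^{-d+1/4-8\theta}.
\end{equation}
The same bound holds for $R^*f$ in place of $Rg$, since $R$ equals its transpose.

Finally we use Lemma \ref{lem:tools}(ii) with $p=2$, taking the conductances of each block as one variable. Resampling a block $Z$ changes $\langle f,Rg\rangle$ by $\langle R^*f,(W-W^Z)R^Zg\rangle$. Here $W-W^Z$ is supported in $Z^{(1)}\times Z^{(1)}$ and has norm $O_\prec(w)$. By \eqref{CT}, the blocks with $Z^{(1)}\not\subset\Lambda$ contribute a negligible amount. For the other blocks we use $x^2y^2\le x^4+y^4$ and the fact that $R^Z$ has the law of $R$. By \eqref{l4} and \eqref{sizes},
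\[
\Var\langle f,Rg\rangle\prec w^2\omega^{-8}\,\omega^{-d+1/4-8\theta}\lesssim\omega^{-4+1/4-9\theta}.
\]
Since $1/4-9\theta>1/5$, this proves Proposition \ref{prop:apriori}.\qed

\section{The effective medium: proof of Proposition \ref{prop:medium}}\label{sec:medium}
This section uses only Lemma \ref{lem:tools}, the bounds \eqref{heat}, and the construction that precedes Proposition \ref{prop:medium}.

\subsection{Fluctuations}

\begin{lemma}\label{lem:row}
For $|z|\le\omega^{2-\delta}$ we have $\sum_{e'}|A(e,e')|\prec1$.
\end{lemma}

\begin{proof}
First let $z=0$. From $K_0=\Pi-\Pi Q_0^2$ and $(1-\Pi\sigma)^{-1}=1+\Pi_a\sigma$ we obtain
\[
A_0=(1+\Pi_a\sigma)(1-\Pi Q_0^2\sigma A_0).
\]
So the row of $A_0$ with index $e$ is $y-A_0^\top\sigma Q_0^2\Pi y$, where $y=\delta_e+\sigma\Pi_a\delta_e$.

Write $y=y_1+y_2$, where $y_1$ is the restriction of $y$ to the edges within distance $\ell$ of $e$. Lemma \ref{lem:tools}(i) and Minkowski's inequality give $\|y_1\|_{\ell^1}\prec1$ and $\|y_2\|\prec L^{-d/2}$. By \eqref{heat}, $Q_0$ maps $\ell^1$ to $\ell^2$ with norm $O(L^{-d/2})$. Hence $\|A_0^\top\sigma Q_0^2\Pi y\|\prec L^{-d/2}$.

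By the Cauchy-Schwarz inequality, the entries of the row within distance $\ell$ of $e$ have absolute sum $O_\prec(1+\ell^{d/2}L^{-d/2})=O_\prec(1)$. The sum of the remaining entries is negligible.

For general $z$ we use a second recursion, based on
\[
A=A_0+A_0(K-K_0)\sigma A .
\]
Suppose that the absolute row sums of $A$ are $O_\prec(\Phi)$. Up to a negligible error, only the rows within distance $O(\ell)$ of $e$ enter the last term. By \eqref{Kbounds} and $|z|L^2\lesssim\omega^\delta$, the row sums are then $O_\prec(1+\omega^\delta\Phi)$. We start from the deterministic bound $\Phi=L^d$ and stop after $\lceil d/\delta\rceil$ steps.
\end{proof}

We can now prove part (i). Let $Z=f^\top Tg$ with $f=Q\delta_{e_1}$ and $g=Q\delta_{e_2}$, so that $Z=U(e_1,e_2)$. By \eqref{Tdiff}, resampling $a_e$ changes $Z$ by
\[
(\sigma_e-\sigma_e')\,(Af)(e)\,(A'g)(e).
\]
By Lemma \ref{lem:row} and \eqref{heat}, this is $O_\prec(L^{-2d})$. The edges $e$ farther than $\ell$ from $e_1$ contribute a negligible amount in total. Lemma \ref{lem:tools}(ii) gives
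\[
Z-\E Z\prec\ell^{d/2}L^{-2d}\prec L^{-3d/2}.
\]
Since $U-\tilde U$ is negligible, this is the bound on $V$. For $W$ we take $f=Q\nabla\delta_x$ and $g=Q\nabla\delta_y$. By \eqref{heat}, each of these gains a factor $L^{-1}$ in the supremum norm.

\subsection{The mean}
In this subsection $z=0$, and the estimates are statements about $L$ alone. For a unit vector $p\in\R^d$ put $v_p:=A_0p$. This is a stationary field, and $v_p(e)\prec1$ by Lemma \ref{lem:row}. It satisfies $v_p=p+K_0\sigma v_p$, and hence $\E v_p=p$.

Let $\boldsymbol\Pi$ be the orthogonal projection, in the space of stationary square integrable fields, onto the closure of the gradients of stationary functions. It annihilates constants. By the spectral theorem for the shifts, $K_0$ acts on that space as $\boldsymbol\Pi(1-Q_0^2)$. The definition of $\psi_p$ is equivalent to $\psi_p=p+\boldsymbol\Pi\sigma\psi_p$. Since $Q_0\sigma v_p=Up$, subtraction gives
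\[
(1-\boldsymbol\Pi\sigma)(v_p-\psi_p)=-\boldsymbol\Pi Q_0(Up-\E Up).
\]
By part (i), $(Up-\E Up)(e)\prec\ell^dL^{-3d/2}\prec L^{-d/2}$. Therefore
\[
\|v_p(e)-\psi_p(e)\|_{L^2}\prec L^{-d/2}.
\]
It follows that $\E Up=\E\sigma v_p=(1-\bar a)p+O_\prec(L^{-d/2})$, which is part (ii).

The difference of the variables $v_p(e)$ at scales $L$ and $2L$ is $O_\prec(L^{-d/2})$ in $L^2$ and $O_\prec(1)$ in $L^8$. By H\"older's inequality it is $O_\prec(L^{-d/6})$ in $L^4$. Summing over the scales $2^jL$, we find that $\psi_p(e)\in L^4$ and
\begin{equation}\label{L4}
\|v_p(e)-\psi_p(e)\|_{L^4}\lesssim L^{-1/4}.
\end{equation}
In particular, $\fv$ is finite.

\subsection{The covariance}
The symbol of the $j$th component of $\nabla$ is $e^{\ii k_j}-1=\ii k_j+O(|k|^2)$. So, up to a relative error $O(\omega)$ in each factor of $\xi$ or $k$, we obtain $\cC_z(\xi,k)$ by contracting $\xi_ik_jk_m\xi_n$ with
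\[
\sum_{y,y',x}\E\big[V((0,i),(y,j))\,V((y',m),(x,n))\big]\,e^{\ii k\cdot(y-y')+\ii\xi\cdot x}.
\]
This sum has $O(\ell^{3d})$ nonzero terms. Each of them is analytic and $O_\prec(L^{-3d})$ on the disc $|z|\le\omega^{2-\delta}$. Replacing the phases by one, and $z=O(\omega^2)$ by zero, therefore changes the sum by $O_\prec(\omega\ell+\omega^\delta)=O_\prec(\omega^\delta)$. Hence
\[
\cC_z(\xi,k)=\sum_x\Cov\big(\tau_{\xi k}(0),\tau_{k\xi}(x)\big)+O_\prec(\omega^{4+\delta}),\qquad\tau_{pq}(x):=\sum_ip_i\,(\tilde Uq)(x,i)\big|_{z=0}.
\]

The variables $\tau_{pq}(x)$ are stationary, and each depends on finitely many conductances. Let $D_eZ:=\E[Z-Z'\mid\cF_e]$ be the martingale difference at the edge $e$. By orthogonality of martingale differences and stationarity,
\[
\sum_x\Cov\big(\tau_{pq}(0),\tau_{qp}(x)\big)=\sum_{e=(0,1),\dots,(0,d)}\E\Big[\Big(\sum_xD_e\tau_{pq}(x)\Big)\Big(\sum_xD_e\tau_{qp}(x)\Big)\Big].
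\]
As $\tilde U$ is symmetric, both inner sums equal $\E[p^\top(\tilde U-\tilde U')q\mid\cF_e]$. For unit vectors $p,q$ we may replace $\tilde U$ by $U$ here, with a negligible error. By \eqref{Tdiff} and $Q_0p=p$,
\[
p^\top(U-U')q=-(a_e-a_e')\,v_p(e)\,v_q'(e).
\]
By \eqref{L4}, the sum of covariances therefore equals $\fv(p,q)+O(L^{-1/4})$. Part (iii) follows by homogeneity.

It remains to show that $\fv(p,p)>0$. Let $e=(0,i)$, and let $v^\circ$ be the value of $v_p(e)$ when $a_e$ is set equal to one. It is independent of $(a_e,a_e')$. The resolvent identity gives
\[
v_p(e)=\big(1+\sigma_e(A_0K_0)(e,e)\big)v^\circ .
\]
The operator $A_0K_0=K_0^{1/2}(1-K_0^{1/2}\sigma K_0^{1/2})^{-1}K_0^{1/2}$ lies between $0$ and $1/\lambda$. So the factor in front of $v^\circ$ lies in $[1,1/\lambda]$. Consequently
\[
v_p(e)v_p'(e)\ge(v^\circ)^2,\qquad\E(v^\circ)^2\ge\lambda^2\,\E v_p(e)^2\ge\lambda^2p_i^2 .
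\]
By the symmetry between $a_e$ and $a_e'$,
\[
\E\big[a_e(a_e-a_e')v_p(e)v_p'(e)\big]=\tfrac12\E\big[(a_e-a_e')^2v_p(e)v_p'(e)\big]\ge\lambda^2\Var(a_e)\,p_i^2 .
\]
We let $L\to\infty$ using \eqref{L4}. Since $a_e$ is $\cF_e$-measurable and bounded by one, the Cauchy-Schwarz inequality gives
\[
\fv(p,p)\ge\lambda^4\Var(a_e)^2\sum_ip_i^4 .
\]
This proves part (iv) and completes the proof of Proposition \ref{prop:medium}.\qed

\end{document}
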